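\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\vol}{\operatorname{vol}}

\title{Expansion Beyond the Degree\\ for Polynomial Images of Finite Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
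We determine how fast a polynomial of given degree can expand finite
sets. For a polynomial $f$ in any number of variables over an infinite
field $K$, write $f(A)=f(A,\dots,A)$. The expansion exponent of $f$ is
the lower limit of $\log|f(A)|/\log|A|$ over large finite sets
$A\subset K$. We prove that the supremum of this exponent over
polynomials of degree $d\ge2$ is exactly $d^{\kappa}$, where $\kappa$
is the Kronecker dimension of $K$. The familiar bound $d$ is thus
special to algebraic coefficients, and real quadratic forms have
arbitrarily large exponents. The proof combines entropy profiles along
a valuation of higher rank with a Brunn--Minkowski inequality for
boundedly many translates. A second argument, based on a weighted
Hausdorff--Young inequality, gives exponents proportional to the number
$n$ of variables. Almost every real quadratic form satisfies
$|f(A)|\ge|A|^{n/4-O(\sqrt n)}$ for all finite $A$, and explicit cubic
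forms reach the exponent $n-O(n^{3/4})$. We also give a quadratic form
in twelve variables with $|f(A)|\ge|A|^3$, and an application to
distinct distances.
\end{abstract}

\tableofcontents

\section{Introduction, definitions, and main results}

\subsection{Background and motivation}

The sum--product phenomenon of Erd\H os and Szemer\'edi \cite{ES}
suggests that a polynomial which mixes addition and multiplication
should enlarge every finite set. Elekes and R\'onyai \cite{ER}
characterized the real polynomials in two variables that do so, and Raz
and Shem-Tov \cite{RST} treated any number of variables. The
quantitative problem is to find polynomials $f$ for which
$|f(A,\dots,A)|\ge|A|^{\alpha}$ holds for all finite $A$ with $\alpha$
as large as possible.

The standard obstruction is the degree. A polynomial of degree $d$ with
integer coefficients takes $O(N^d)$ values on $\{1,\dots,N\}$, and the
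same is true for algebraic coefficients. This bound can be attained.
Balog and Roche-Newton \cite{BRN} proved that, for a set $A$ of positive
reals, sums of $4^{d-1}$ products of $d$ elements of $A$ take
$\gg_d|A|^d$ values. Garaev and Konyagin \cite{GK} recently reached the
exponent $d$ over $\mathbb C$ with a form of degree $d$ in $d+2$
variables. In degree two, Roche-Newton and Rudnev \cite{RNR} showed that
$|(A-A)(A-A)|\gg|A|^2/\log|A|$, whereas the superquadratic expanders of
Balog, Roche-Newton and Zhelezov \cite{BRZ} are polynomials of higher
degree or rational functions.

Intervals cease to be an obstruction once the coefficients are
transcendental. In degree one this has no effect on the exponent.
Konyagin and \L aba \cite{KL} found other sets, for which
$|A+\lambda A|\le e^{O(\sqrt{\log|A|})}|A|$, and Conlon and Lim
\cite{CL} proved a lower bound of the same shape. In higher degree one
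is left with the following problem.

\medskip
\noindent\emph{How large can the expansion exponent of a polynomial of
degree $d$ over a given field be? In particular, is it bounded in terms
of $d$ over $\R$, and can a quadratic polynomial be a superquadratic
expander?}
\medskip

We have not seen an answer conjectured in print, and we know of no
earlier polynomial, over any field, whose exponent was shown to exceed
its degree. The present paper determines the supremum for every field
and every degree.

Several ideas from other settings enter the proofs. Valuations of higher
rank turn products of linear spaces into sums of sets in the theory of
Newton--Okounkov bodies \cite{Ok,LM,KK}, and Yuan \cite{Yuan} used a
prime as one coordinate of such a valuation. Decomposing entropy by
scale is the principle of the local entropy averages of Hochman and
Shmerkin \cite{HS}. Zhang, Zeng and Wang \cite{ZZW} use a related
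distribution of entropy along the levels of a tree for sum--product
estimates in number fields. Adding a discrete cube to a sumset in order
to apply the Brunn--Minkowski inequality is a device of Green and Tao
\cite{GT}; see \cite{BIKM} for several summands. Sumsets generated by
few translates are studied in \cite{BLT,FLPZ,JM}. None of these results
is used as a black box. The external inputs are the three classical
statements of Section~\ref{sec:inputs}.

\subsection{Definitions and main results}

For a polynomial $f$ in $n$ variables and a set $A$, put
\[
 f(A)=\{f(a_1,\dots,a_n):a_1,\dots,a_n\in A\}.
\]
All sets $A$ below are finite and nonempty. Logarithms are natural, and
$H$ denotes Shannon entropy. A \emph{form} is a homogeneous polynomial,
and $e_1,e_2,\dots$ are the standard basis vectors of $\Z^k$.

\begin{definition}[Expansion exponent and Kronecker dimension]
Let $K$ be an infinite field. The expansion exponent of a polynomial $f$
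over $K$ is
\[
 \alpha_K(f)=\liminf_{A\subset K,\ |A|\to\infty}
 \frac{\log|f(A)|}{\log|A|}.
\]
The Kronecker dimension of $K$ is
\[
 \kappa(K)=
 \begin{cases}
 1+\operatorname{trdeg}(K/\Q),&\operatorname{char}K=0,\\
 \operatorname{trdeg}(K/\F_p),&\operatorname{char}K=p>0.
 \end{cases}
\]
\end{definition}

The first theorem answers the problem above. It places no restriction on
the number of variables.

\begin{theorem}[The optimal exponent in each degree]\label{thm:sharp}
Let $K$ be an infinite field and let $d\ge2$. Then
\begin{equation}\label{eq:sharp}
 \sup_{\deg f=d}\alpha_K(f)=d^{\kappa(K)},
\end{equation}
where both sides may be infinite. More precisely, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\kappa(K)<\infty$, then $\alpha_K(f)\le d^{\kappa(K)}$ for
every polynomial $f$ over $K$ of degree at most $d$.
\item For every integer $1\le k\le\kappa(K)$ and every
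$0<\varepsilon<1/2$, there is a form $f$ of degree $d$ over $K$ such
that
\[
 |f(A)|\ge|A|^{d^k-\varepsilon}
\]
for every finite set $A$ in every extension field of $K$. It has
$O_{d,k}(\varepsilon^{-k(d-1)}\log(1/\varepsilon))$ variables.
\end{enumerate}
\end{theorem}

Over $\R$ and $\mathbb C$ the only remaining constraint is the trivial
bound $|f(A)|\le|A|^n$. The second theorem shows that, in each degree
$d\ge2$, a typical polynomial attains this exponent up to a constant
factor, and that degree three suffices to attain it asymptotically.

\begin{theorem}[Exponents proportional to the number of variables]
\label{thm:linear}
There is an absolute constant $C$ such that the following hold over every
field $L$. Algebraic independence is understood over the prime field.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $f\in L[x_1,\dots,x_n]$ have degree $d\ge2$, and suppose that
the coefficients of the $\binom nd$ squarefree monomials of degree $d$
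are algebraically independent. Then, for every finite $A\subset L$,
\[
 |f(A)|\ge|A|^{\frac{n}{2^{d-1}d}-C\sqrt n}.
\]
In particular, for Lebesgue almost every real quadratic form in $n$
variables, the bound $|f(A)|\ge|A|^{n/4-C\sqrt n}$ holds for all finite
$A\subset\R$.
\item Let $\lambda_{ij}\in L$, $1\le i,j\le r$, be algebraically
independent. The cubic form
\begin{equation}\label{eq:cubic}
 f=\sum_{i,j=1}^r\lambda_{ij}\,x_{ij}\,(y_i-z_i)(y'_j-z'_j)
\end{equation}
in $n=r^2+4r$ variables satisfies $|f(A)|\ge|A|^{n-Cn^{3/4}}$ for every
finite $A\subset L$.
\end{enumerate}
\end{theorem}

The two theorems are complementary. Theorem~\ref{thm:sharp} is sharp in
terms of the coefficient field but uses many variables.
Theorem~\ref{thm:linear} is economical in variables but uses many
transcendental coefficients.

\subsection{Examples covered by the theorems}

In degree two the supremum in \eqref{eq:sharp} is $2$ over number fields
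and over $\F_p(t)$. It is $4$ over $\Q(\pi)$ and over $\F_p(s,t)$, and it
is infinite over $\R$. Real coefficients for Theorem~\ref{thm:linear}
can be written down explicitly: by the Lindemann--Weierstrass theorem,
the numbers $e^{\sqrt p}$, with $p$ prime, are algebraically independent.

Few variables are needed to pass the degree.
Proposition~\ref{prop:twelve} shows that
\begin{equation}\label{eq:twelve}
 Q=x_1(y_1-z_1)+2x_2(y_2-z_2)+\pi x_3(y_3-z_3)+\pi^{-1}x_4(y_4-z_4)
\end{equation}
satisfies $|Q(A)|\ge|A|^3$ for every finite $A\subset\mathbb C$.

There is also a geometric consequence. A cubical grid of $N$ points in
$\R^n$ determines $O_n(N^{2/n})$ distances. If the coordinate axes are
stretched by algebraically independent factors, then every Cartesian
power $A^n$ with $N$ points determines at least $N^{1/2-O(n^{-1/2})}$
distances; see Proposition~\ref{prop:distances}.

\subsection{Overview of the proofs}

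Fixing suitable variables, after taking differences if necessary,
reduces each lower bound to one for a set $c_1A+\dots+c_mA$. Here the
$c_i$ are built from the coefficients of $f$ and from elements of $A-A$
that we may choose. Let $\nu$ be a valuation with value group $\Gamma$.
The entropy of a uniform element of $A$ splits into contributions
$p(\gamma)$, one for each $\gamma\in\Gamma$. Multiplication by $c$
translates this profile by $\nu(c)$, and the profile of an independent
sum dominates the profile of each summand. Hence
\[
 \log|c_1A+\dots+c_mA|\ge\sum_{\gamma\in\Gamma}\max_i p(\gamma-\nu(c_i)).
\]
The profile is supported on the valuations of elements of $A-A$, so it
can be translated by any point of its own support. The problem becomes
one of making a bounded number of such translates cover a large region.

If $k\le\kappa(K)$, then $K$ contains $k$ elements whose valuations can
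be made linearly independent; in characteristic zero one of them is the
number $2$. Monomials in these elements thicken the translates in $k$
directions. A rearrangement inequality then shows that boundedly many
random translates almost achieve the Brunn--Minkowski factor $d^k$. This
proves Theorem~\ref{thm:sharp}(ii). Part (i) follows from boxes of
polynomials.

For Theorem~\ref{thm:linear}, every translate receives its own
independent direction. We show that $m$ such translates have total
expected overlap $O(\sqrt m)$ times the size of one of them. To treat a
generic polynomial, we add one more coordinate to the valuation. It makes
all but one term of each $c_i$ negligible.

\section{Valuation-theoretic and analytic inputs}\label{sec:inputs}

\subsection{Valuations with prescribed values}

A valuation on a field $L$, with values in an ordered abelian group
$\Gamma$, is a map $\nu:L\to\Gamma\cup\{\infty\}$ such that
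$\nu(x)=\infty$ only for $x=0$, and
\[
 \nu(xy)=\nu(x)+\nu(y),\qquad \nu(x+y)\ge\min\{\nu(x),\nu(y)\}.
\]
The last inequality is an equality when $\nu(x)\ne\nu(y)$. We always
order $\Z^k$ lexicographically.

\begin{proposition}[Gauss and Chevalley extensions]\label{prop:valuation}
Let $P\subset L$ be fields, and let $\nu_0$ be a valuation on $P$ with
values in an ordered abelian group $\Lambda$. Let
$\lambda_1,\dots,\lambda_s\in L$ be algebraically independent over $P$,
and let $\gamma_1,\dots,\gamma_s\in\Lambda$ generate $\Lambda$ together
with $\nu_0(P^\times)$. Then $\nu_0$ extends to a valuation $\nu$ on $L$
with $\nu(\lambda_i)=\gamma_i$ for all $i$, whose value group contains
$\Lambda$ as an ordered subgroup.
\end{proposition}

On $P[\lambda_1,\dots,\lambda_s]$ the extension is
$\nu(\sum_wa_w\lambda^w)=\min_w(\nu_0(a_w)+\sum_iw_i\gamma_i)$, and
Chevalley's theorem extends it to $L$. See
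\cite[Sections~2.2 and~3.1]{EP}.

\subsection{Rearrangement and Hausdorff--Young inequalities}

For $E\subset\R^k$ of finite measure, let $E^*$ be the open ball centered
at the origin with the same volume. We use the following case of the
inequality of Brascamp, Lieb and Luttinger \cite{BLL}.

\begin{proposition}[Rearrangement]\label{prop:BLL}
For measurable sets $W,E_1,\dots,E_d\subset\R^k$ of finite measure,
\[
 \int_W\one_{E_1}*\dots*\one_{E_d}
 \le\int_{W^*}\one_{E_1^*}*\dots*\one_{E_d^*}.
\]
\end{proposition}

For a finitely supported function $g$ on $\Z^k$, put
$\widehat g(\theta)=\sum_xg(x)e^{2\pi ix\cdot\theta}$, where
$\theta\in\T^k=(\R/\Z)^k$. The last input is the Hausdorff--Young
inequality on $\Z$:
\begin{equation}\label{eq:HY}
 \|\widehat g\|_{L^4(\T)}\le\|g\|_{\ell^{4/3}(\Z)}.
\end{equation}

\section{Entropy and localization preliminaries}

Throughout this section $\nu$ is a valuation on a field $L$ with value
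group $\Gamma$. Random variables take finitely many values.

\subsection{Entropy profiles}

For $\gamma\in\Gamma$, consider the additive subgroups
\[
 O_\gamma=\{x\in L:\nu(x)\ge\gamma\},\qquad
 M_\gamma=\{x\in L:\nu(x)>\gamma\}.
\]
The \emph{profile} of an $L$-valued random variable $Z$ is the
nonnegative function
\[
 p_Z(\gamma)=H(Z\bmod M_\gamma\mid Z\bmod O_\gamma).
\]
For a finite set $A\subset L$, put
$S(A)=\{\nu(a-a'):a,a'\in A,\ a\ne a'\}$.

\begin{lemma}[Properties of profiles]\label{lem:profile}
Let $Z$ take its values in a finite set $A$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The profile $p_Z$ vanishes outside $S(A)$, and
$\sum_\gamma p_Z(\gamma)=H(Z)$.
\item If $c\ne0$, then $p_{cZ}(\gamma)=p_Z(\gamma-\nu(c))$.
\item If $Z'$ is independent of $Z$, then $p_{Z+Z'}\ge p_Z$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\gamma\notin S(A)$, congruence modulo $O_\gamma$ and congruence
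modulo $M_\gamma$ agree on $A$, so $p_Z(\gamma)=0$. List $S(A)$ as
$\gamma_1<\dots<\gamma_s$. All elements of $A$ are congruent modulo
$O_{\gamma_1}$. Congruence modulo $M_{\gamma_i}$ agrees on $A$ with
congruence modulo $O_{\gamma_{i+1}}$, and distinct elements of $A$ are
incongruent modulo $M_{\gamma_s}$. The chain rule gives (i).

Part (ii) holds because multiplication by $c$ maps $O_{\gamma-\nu(c)}$
onto $O_\gamma$ and $M_{\gamma-\nu(c)}$ onto $M_\gamma$. For (iii),
conditioning on $Z'$ gives
\begin{align*}
 p_{Z+Z'}(\gamma)
 &\ge H\bigl((Z+Z')\bmod M_\gamma\mid(Z+Z')\bmod O_\gamma,\,Z'\bigr)\\
 &=H(Z\bmod M_\gamma\mid Z\bmod O_\gamma,\,Z')=p_Z(\gamma).\qedhere
\end{align*}
\end{proof}

\begin{lemma}[From linear forms to translates]\label{lem:translates}
Let $A\subset L$ be finite. There are sets $U_u\subset S(A)$, $u>0$, with
\begin{equation}\label{eq:mass}
 \int_0^\infty|U_u|\,du=\log|A|,
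\end{equation}
such that, for all $m\ge1$ and all $c_1,\dots,c_m\in L^\times$,
\begin{equation}\label{eq:union}
 \log|c_1A+\dots+c_mA|
 \ge\int_0^\infty\Bigl|\bigcup_{i=1}^m(U_u+\nu(c_i))\Bigr|\,du.
\end{equation}
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_m$ be independent and uniform on $A$, with common
profile $p$. Put $U_u=\{\gamma:p(\gamma)>u\}$. Then \eqref{eq:mass} is
Lemma~\ref{lem:profile}(i). For $Z=\sum_ic_iX_i$, the three parts of that
lemma give
\[
 \log|c_1A+\dots+c_mA|\ge H(Z)=\sum_\gamma p_Z(\gamma)
 \ge\sum_\gamma\max_ip(\gamma-\nu(c_i)).
\]
By the layer-cake formula, the last sum is the right-hand side of
\eqref{eq:union}.
\end{proof}

\subsection{Localization to a lattice}

The group $\Gamma$ may be much larger than the lattice on which we have
prescribed $\nu$. We handle this by drawing all translations from the
coset that contains the largest part of $S(A)$.

\begin{proposition}[Transfer principle]\label{prop:transfer}
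Let $\Lambda$ be a subgroup of $\Gamma$, and let $A\subset L$ be finite
with $|A|\ge2$. There are $\gamma_0\in\Gamma$, a nonempty finite set
$B\subset\Lambda$, and elements
\begin{equation}\label{eq:b}
 b(t)\in A-A,\qquad\nu(b(t))=\gamma_0+t\qquad(t\in B),
\end{equation}
with the following property. Suppose that $c_1,\dots,c_m\in L^\times$ are
random and that $\nu(c_i)=\gamma+\tau_i$, where $\gamma\in\Gamma$ is
fixed and $\tau_i\in\Lambda$. If
\begin{equation}\label{eq:hyp}
 \E\Bigl|\bigcup_{i=1}^m(U+\tau_i)\Bigr|\ge\beta|U|
 \qquad\text{for all }U\subset\Lambda\text{ with }1\le|U|\le|B|,
\end{equation}
then $|c_1A+\dots+c_mA|\ge|A|^\beta$ for some outcome.
\end{proposition}

\begin{proof}
Choose a coset $\gamma_0+\Lambda$ containing as many points of $S(A)$ as
possible, and write its intersection with $S(A)$ as $\gamma_0+B$. The
elements \eqref{eq:b} exist by the definition of $S(A)$.

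Split each set $U_u$ of Lemma~\ref{lem:translates} along the cosets of
$\Lambda$, say $U_u=\bigsqcup_j(g_j+U_{u,j})$ with
$U_{u,j}\subset\Lambda$. Since $U_u\subset S(A)$, we have
$|U_{u,j}|\le|B|$. Translation by $\gamma+\tau_i$ sends the $j$-th piece
into $g_j+\gamma+\Lambda$, and these cosets are distinct. Therefore
\[
 \E\Bigl|\bigcup_i(U_u+\nu(c_i))\Bigr|
 =\sum_j\E\Bigl|\bigcup_i(U_{u,j}+\tau_i)\Bigr|\ge\beta|U_u|.
\]
Integrating in $u$ and using \eqref{eq:mass} and \eqref{eq:union}, we get
$\E\log|c_1A+\dots+c_mA|\ge\beta\log|A|$.
\end{proof}

For a nonempty finite set $B\subset\Z^k$, an \emph{$\ell$-step sample
from $B$} is a sum of $\ell$ independent uniform elements of $B$. Every
lower bound in this paper is trivial when $|A|=1$, so we assume
$|A|\ge2$ from now on.

\section{Proof of the lower bound in Theorem~\ref{thm:sharp}}
\label{sec:sharp}

Fix $d\ge2$ and $k\ge1$, and put $V=\{0,1,\dots,d-1\}^k$.

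\subsection{Brunn--Minkowski with boundedly many translates}

Let $D\subset\R^k$ be the centered ball of volume one, and let
$h_0=\one_D*\dots*\one_D$, with $d$ factors. For $m\ge2$, define
\[
 \phi_m(y)=1-(1-y)^m,\qquad\beta_m=\int_{\R^k}\phi_m(h_0(x))\,dx.
\]

\begin{lemma}[Random translates]\label{lem:BM}
Let $U,B\subset\Z^k$ be finite with $1\le|U|\le|B|$, and let
$\sigma_1,\dots,\sigma_m$ be independent $(d-1)$-step samples from $B$.
Then
\begin{equation}\label{eq:BM}
 \E\Bigl|\bigcup_{l=1}^m(U+\sigma_l+V)\Bigr|\ge\beta_m|U|.
\end{equation}
Moreover, for every $0<\eta<1$,
\begin{equation}\label{eq:beta}
 \beta_m\ge d^k(1-\eta)^k
 \bigl(1-\exp(-m(\eta/d)^{k(d-1)})\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a finite set $E\subset\Z^k$, write $\widetilde E=E+[0,1)^k$, so that
$\vol\widetilde E=|E|$. Add to each $\sigma_l$ a sum of $d-1$ independent
uniform points of $[0,1)^k$, and call the result $\widetilde\sigma_l$.
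The $\widetilde\sigma_l$ are independent with density $g^{*(d-1)}$, where
$g=\one_{\widetilde B}/|B|$. Also
\[
 \widetilde U+\widetilde\sigma_l\subset U+\sigma_l+[0,d)^k
 =U+\sigma_l+V+[0,1)^k.
\]
A point $x$ lies in $\widetilde U+\widetilde\sigma_l$ with probability
$h(x)$, where $h=\one_{\widetilde U}*g^{*(d-1)}$. The left-hand side of
\eqref{eq:BM} is therefore at least
\[
 \E\vol\bigcup_l(\widetilde U+\widetilde\sigma_l)=\int\phi_m(h).
\]

The density $g$ is the average of $\one_{\widetilde{B'}}/|U|$ over the
subsets $B'\subset B$ of size $|U|$. Hence $h$ is an average of functions
\[
 h'=|U|^{1-d}\,\one_{\widetilde U}*\one_{\widetilde B_1}*\dots*
 \one_{\widetilde B_{d-1}},\qquad|B_j|=|U|,
\]
all with values in $[0,1]$. Since $\phi_m$ is concave on $[0,1]$, it
suffices to show that $\int\phi_m(h')\ge\beta_m|U|$.

Replacing the $d$ sets in $h'$ by centered balls of the same volume gives
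the function $h^*(x)=h_0(|U|^{-1/k}x)$. For $y>0$ and $W=\{h'>y\}$,
Proposition~\ref{prop:BLL} yields
\[
 \int(h'-y)_+=\int_W(h'-y)\le\int_{W^*}(h^*-y)\le\int(h^*-y)_+.
\]
Since $\int h'=\int h^*=|U|$, it follows that
$\int\min\{h',y\}\ge\int\min\{h^*,y\}$. Now
$\phi_m(0)=\phi_m'(1)=0$, so
\[
 \phi_m(z)=\int_0^1\min\{z,y\}\,(-\phi_m''(y))\,dy
 \qquad(0\le z\le1),
\]
and $-\phi_m''\ge0$. We conclude that
$\int\phi_m(h')\ge\int\phi_m(h^*)=\beta_m|U|$.

For \eqref{eq:beta}, let $x\in(1-\eta)dD$. If $x_1,\dots,x_{d-1}$ lie in
$x/d+(\eta/d)D$, then these points and $x-x_1-\dots-x_{d-1}$ all lie in
$D$. Thus $h_0\ge(\eta/d)^{k(d-1)}$ on a ball of volume $d^k(1-\eta)^k$.
The inequality $\phi_m(y)\ge1-e^{-my}$ finishes the proof.
\end{proof}

\subsection{The expanding forms}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(ii)}]
In characteristic $p$, choose $\xi_1,\dots,\xi_k\in K$ algebraically
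independent over $\F_p$. In characteristic zero, put $\xi_1=2$ and choose
$\xi_2,\dots,\xi_k\in K$ algebraically independent over $\Q$. Write
$\xi^w=\xi_1^{w_1}\cdots\xi_k^{w_k}$, and set
\begin{equation}\label{eq:form}
 f=\sum_{l=1}^m\Bigl(\sum_{w\in V}\xi^wx_{l,w}\Bigr)
 \prod_{j=1}^{d-1}(y_{l,j}-z_{l,j}).
\end{equation}
This is a form of degree $d$ in $m(d^k+2d-2)$ variables.

Let $L$ be an extension of $K$, and let $A\subset L$ be finite. By
Proposition~\ref{prop:valuation}, there is a valuation on $L$ whose value
group contains $\Lambda=\Z^k$ and for which $\nu(\xi_i)=e_i$ for all $i$.
Here $\nu_0$ is trivial in characteristic $p$, and it is the $2$-adic
valuation, with values in $\Z e_1$, in characteristic zero.

Take $\gamma_0$, $B$ and $b(t)$ from Proposition~\ref{prop:transfer}. Let
the $t_{l,j}$ be independent and uniform in $B$, and choose
$y_{l,j},z_{l,j}\in A$ with $y_{l,j}-z_{l,j}=b(t_{l,j})$. For every
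outcome,
\[
 f(A)\supset\sum_{l,w}c_{l,w}A,\qquad
 c_{l,w}=\xi^w\prod_{j=1}^{d-1}b(t_{l,j}).
\]
We have $\nu(c_{l,w})=(d-1)\gamma_0+\sigma_l+w$, where the
$\sigma_l=\sum_jt_{l,j}$ are independent $(d-1)$-step samples from $B$.
Lemma~\ref{lem:BM} verifies \eqref{eq:hyp} with $\beta=\beta_m$, and
hence $|f(A)|\ge|A|^{\beta_m}$.

Finally, take $\eta=\varepsilon/(2kd^k)$ and
$m=\lceil(d/\eta)^{k(d-1)}\log(2d^k/\varepsilon)\rceil$. Then
\eqref{eq:beta} gives $\beta_m\ge d^k-\varepsilon$.
\end{proof}

Part (i) and the identity \eqref{eq:sharp} are completed in
Section~\ref{sec:examples}.

\section{Linear exponents from a weighted Hausdorff--Young inequality}

This section proves Theorem~\ref{thm:linear}. The analytic reason behind
it is that near-extremizers of \eqref{eq:HY} are close to point masses, a
phenomenon studied by Charalambides and Christ \cite{CC}. We prove
directly the quantitative form that we need.

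\subsection{The weighted inequality}

\begin{lemma}[One-dimensional estimate]\label{lem:oneD}
Put $C_0=450^3$. For $0\le a\le1$ and every finitely supported
$g:\Z\to\mathbb C$,
\[
 \int_\T|\widehat g(\theta)|^4(1+a\cos2\pi\theta)\,d\theta
 \le(1+C_0a^4)\|g\|_{4/3}^4.
\]
\end{lemma}

\begin{proof}
Expanding the integral shows that it does not decrease when $g$ is
replaced by $|g|$. We may thus assume that $g=p^{3/4}$, where $p$ is a
probability vector. The integral is then $E_0+aE_1$, where
\[
 E_s=\sum_{j_1+j_2-j_3-j_4=s}g(j_1)g(j_2)g(j_3)g(j_4).
\]
Put $\eta=1-\max p$. We claim that
\begin{equation}\label{eq:E}
 E_1\le4\eta^{3/4},\qquad E_0\le1-\frac{\eta}{150}.
\end{equation}
The lemma follows from this, since the maximum of
$4a\eta^{3/4}-\eta/150$ over $\eta\ge0$ is $450^3a^4$.

Let $T(g_1,g_2,g_3,g_4)$ be the four-linear sum with
$E_1=T(g,g,g,g)$. By H\"older's inequality and \eqref{eq:HY},
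$|T(g_1,\dots,g_4)|\le\prod_i\|g_i\|_{4/3}$. Write $g=g'+g''$, where $g'$
is the restriction of $g$ to one point at which it is largest. Then
$\|g''\|_{4/3}=\eta^{3/4}$ and $T(g',g',g',g')=0$. Replacing $g$ by $g'$
in one argument at a time proves the first bound in \eqref{eq:E}.

For the second, let $\Omega=\{j\in\Z^4:j_1+j_2=j_3+j_4\}$. For
$1\le i\le4$, the formula $P_i(j)=\prod_{l\ne i}p(j_l)$ defines a
probability measure on $\Omega$. Under $P_i$, the three coordinates other
than $j_i$ are independent with law $p$. Put $P=(P_1+P_2)/2$ and
$P'=(P_3+P_4)/2$. By the arithmetic--geometric mean inequality,
\begin{equation}\label{eq:hellinger}
 E_0=\sum_\Omega(P_1P_2P_3P_4)^{1/4}\le\sum_\Omega\sqrt{PP'}
 =1-\frac12\sum_\Omega\bigl(\sqrt{P'}-\sqrt P\bigr)^2.
\end{equation}
Consider the event $G\subset\Omega$ with the four equivalent descriptions
\[
 j_3<j_2<j_4,\qquad j_3<j_1<j_4,\qquad
 j_4>\max\{j_1,j_2\},\qquad j_3<\min\{j_1,j_2\}.
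\]
The $i$-th description does not involve $j_i$. For independent
$N_1,N_2,N_3$ with law $p$, let $q$ be the probability that they are
pairwise distinct, and let $q'=\mathbb P(N_1=N_2\ne N_3)$. Then
\[
 P_1(G)=P_2(G)=\frac q6,\qquad P_3(G)+P_4(G)=\frac{2q}3+q'.
\]
Thus $\mu:=P'(G)=q/3+q'/2$ satisfies $P(G)\le\mu/2$ and
\[
 \mu\ge\frac{q+3q'}6=\frac16\Bigl(1-\sum_jp(j)^3\Bigr)\ge\frac\eta6.
\]
By the triangle inequality in $\ell^2(G)$, the last sum in
\eqref{eq:hellinger} is at least $(1-2^{-1/2})^2\mu\ge2\mu/25$. Hence
$E_0\le1-\mu/25\le1-\eta/150$.
\end{proof}

The estimate tensorizes by the standard argument; compare \cite{Beckner}.

\begin{corollary}[Product weights]\label{cor:tensor}
Let $a_1,\dots,a_k\in[0,1]$ and
$W(\theta)=\prod_i(1+a_i\cos2\pi\theta_i)$. For every finitely supported
$g$ on $\Z^k$,
\[
 \int_{\T^k}|\widehat g|^4W\le\prod_i(1+C_0a_i^4)\,\|g\|_{4/3}^4.
\]
\end{corollary}

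\begin{proof}
Put $g_j=g(\cdot,j)$, a function on $\Z^{k-1}$, and let $W'$ be the
product of the first $k-1$ factors of $W$. Lemma~\ref{lem:oneD} in the
last variable, followed by Minkowski's inequality in $L^3(W')$, gives
\[
 \frac{\int|\widehat g|^4W}{1+C_0a_k^4}
 \le\int\Bigl(\sum_j|\widehat{g_j}|^{4/3}\Bigr)^3W'
 \le\Bigl(\sum_j\Bigl(\int|\widehat{g_j}|^4W'\Bigr)^{1/3}\Bigr)^3.
\]
Induction on $k$ completes the proof.
\end{proof}

\subsection{Almost disjoint translates}

\begin{proposition}[Total overlap]\label{prop:overlap}
There is an absolute constant $C_1\ge1$ with the following property. Let
$U,B\subset\Z^k$ be finite with $1\le|U|\le|B|$. For $\ell\ge1$, put
\[
 R_\ell(x)=\E\,|(U+\sigma)\cap(U+\sigma'+x)|,
\]
where $\sigma,\sigma'$ are independent $\ell$-step samples from $B$.
Then, for every nonempty $I\subset\{1,\dots,k\}$,
\begin{equation}\label{eq:overlap}
 \sum_{i,j\in I,\ i\ne j}R_\ell(e_i-e_j)\le C_1|I|^{1/2}|U|.
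\end{equation}
Consequently, if $\sigma_1,\dots,\sigma_k$ are independent $\ell$-step
samples from $B$, then
\begin{equation}\label{eq:simplex}
 \E\Bigl|\bigcup_{i=1}^k(U+\sigma_i+e_i)\Bigr|\ge(k-C_1\sqrt k)|U|.
\end{equation}
\end{proposition}

\begin{proof}
Put $a=(C_0|I|)^{-1/4}$ and $W=\prod_{i\in I}(1+a\cos2\pi\theta_i)$. The
function $W$ is nonnegative, and so are its Fourier coefficients. The
coefficient at $e_i-e_j$ is $a^2/4$ for distinct $i,j\in I$. The function
$R_\ell$ is also nonnegative, and
\[
 \widehat{R_\ell}=|\widehat{\one_U}|^2
 \bigl(|\widehat{\one_B}|/|B|\bigr)^{2\ell}
 \le|B|^{-2}|\widehat{\one_U}|^2|\widehat{\one_B}|^2.
\]
Parseval's identity, the Cauchy--Schwarz inequality and
Corollary~\ref{cor:tensor} now give
\begin{align*}
 \frac{a^2}4\sum_{i,j\in I,\ i\ne j}R_\ell(e_i-e_j)
 &\le\int\widehat{R_\ell}\,W
 \le|B|^{-2}\Bigl(\int|\widehat{\one_U}|^4W\Bigr)^{1/2}
 \Bigl(\int|\widehat{\one_B}|^4W\Bigr)^{1/2}\\
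 &\le(1+C_0a^4)^{|I|}\,|U|^{3/2}|B|^{-1/2}\le3|U|.
\end{align*}
This is \eqref{eq:overlap} with $C_1=12\sqrt{C_0}$. The size of a union
is at least the sum of the sizes minus the sum of the sizes of the
pairwise intersections, so \eqref{eq:simplex} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:linear}}

\begin{proof}[Proof of Theorem~\ref{thm:linear}\textup{(i)}]
Put $m=\lfloor n/d\rfloor$. If $m\le1$, the asserted exponent is negative
for $C\ge1$, so assume $m\ge2$. Select $d$ disjoint blocks
$x,y^{(1)},\dots,y^{(d-1)}$ of $m$ variables each. Give the remaining
variables fixed values in $A$. This does not change the coefficients of
degree $d$ in the selected variables. For
$J=(j_1,\dots,j_{d-1})\in\{1,\dots,m\}^{d-1}$, let $\lambda_{i,J}$ be the
coefficient of
\begin{equation}\label{eq:monomial}
 x_i\,y^{(1)}_{j_1}\cdots y^{(d-1)}_{j_{d-1}}.
\end{equation}
These coefficients are algebraically independent by hypothesis.

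Fix vectors $y^{(l)},z^{(l)}\in A^m$ for $1\le l\le d-1$. In each block
$l$, take the difference between the values of $f$ at $y^{(l)}$ and at
$z^{(l)}$. The resulting mixed difference is a signed sum of $2^{d-1}$
values of $f$. It annihilates every monomial that misses one of these
$d-1$ blocks. As $\deg f=d$, a monomial that meets all of them and
involves $x$ has the form \eqref{eq:monomial}. The mixed difference is
therefore a constant plus $\sum_ic_ix_i$, where
\begin{equation}\label{eq:ci}
 c_i=\sum_J\lambda_{i,J}\prod_{l=1}^{d-1}
 \bigl(y^{(l)}_{j_l}-z^{(l)}_{j_l}\bigr).
\end{equation}
It follows that
\begin{equation}\label{eq:differences}
 |c_1A+\dots+c_mA|\le|f(A)|^{2^{d-1}}.
\end{equation}

Apply Proposition~\ref{prop:valuation} with the trivial valuation on the
prime field and with the lexicographically ordered group $\Z\times\Z^m$.
We obtain a valuation on $L$ such that
\[
 \nu(\lambda_{i,J})=
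 \begin{cases}
 (0,e_i),&J=(i,\dots,i),\\
 (1,0),&\text{otherwise}.
 \end{cases}
\]
Use Proposition~\ref{prop:transfer} with the subgroup
$\Lambda=\{0\}\times\Z^m$, which we identify with $\Z^m$. Let the
$t_{l,j}$ be independent and uniform in $B$, and arrange that
$y^{(l)}_j-z^{(l)}_j=b(t_{l,j})$.

The term of \eqref{eq:ci} with $J=(i,\dots,i)$ has valuation in
$(d-1)\gamma_0+\Lambda$. Every other term has valuation in
$(d-1)\gamma_0+(1,0)+\Lambda$, which is strictly larger. Hence
$c_i\ne0$ and
\[
 \nu(c_i)=(d-1)\gamma_0+\sigma_i+e_i,\qquad
 \sigma_i=\sum_{l=1}^{d-1}t_{l,i}.
\]
The $\sigma_i$ are independent $(d-1)$-step samples from $B$. By
\eqref{eq:simplex} and Proposition~\ref{prop:transfer}, some outcome
satisfies $|c_1A+\dots+c_mA|\ge|A|^{m-C_1\sqrt m}$. Combining this with
\eqref{eq:differences} proves the bound, with $C=C_1+1$.

The last assertion follows because real coefficient vectors that are
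algebraically dependent form a countable union of proper algebraic sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}\textup{(ii)}]
Let $\Lambda=\Z^{r^2}$, with basis $(e_{ij})$, and choose a valuation
with $\nu(\lambda_{ij})=e_{ij}$. In the notation of
Proposition~\ref{prop:transfer}, take $y_i-z_i=b(t_i)$ and
$y'_j-z'_j=b(t'_j)$, where all $t_i,t'_j$ are independent and uniform in
$B$. The coefficient of $x_{ij}$ in \eqref{eq:cubic} then has valuation
$2\gamma_0+\tau_{ij}$, where
\[
 \tau_{ij}=t_i+t'_j+e_{ij}.
\]

Let $U\subset\Lambda$ with $1\le|U|\le|B|$. For distinct index pairs, the
expected size of $(U+\tau_{ij})\cap(U+\tau_{i'j'})$ is
$R_1(e_{i'j'}-e_{ij})$ if the pairs share a row or a column. Otherwise it
is $R_2(e_{i'j'}-e_{ij})$. Apply \eqref{eq:overlap} with $\ell=1$ to each
of the $2r$ rows and columns, and with $\ell=2$ to the whole index set.
The total expected overlap is at most $C_1(2r^{3/2}+r)|U|$, so
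\[
 \E\Bigl|\bigcup_{i,j}(U+\tau_{ij})\Bigr|\ge(r^2-3C_1r^{3/2})|U|.
\]
Proposition~\ref{prop:transfer} gives
$|f(A)|\ge|A|^{r^2-3C_1r^{3/2}}$. Since $r^2=n-4r$ and $r\le\sqrt n$, the
exponent is at least $n-(3C_1+4)n^{3/4}$.
\end{proof}

\section{Examples and matching obstructions}\label{sec:examples}

We first prove the two concrete statements from the introduction. We
then construct the sets which show that Theorem~\ref{thm:sharp}(ii) is
sharp.

\begin{proposition}[A superquadratic quadratic form]\label{prop:twelve}
The form $Q$ in \eqref{eq:twelve} satisfies $|Q(A)|\ge|A|^3$ for every
finite $A\subset\mathbb C$.
\end{proposition}

\begin{proof}
Choose a valuation on $\mathbb C$ with $\nu(2)=e_1$ and $\nu(\pi)=e_2$.
Its value group $\Gamma$ is torsion-free, so it embeds in the vector
space $\Gamma\otimes\Q$. Put $S=S(A)$. For any $s_1,\dots,s_4\in S$, the
set $Q(A)$ contains a set $c_1A+\dots+c_4A$ whose coefficients have
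valuations
\[
 \tau_1=s_1,\qquad\tau_2=s_2+e_1,\qquad
 \tau_3=s_3+e_2,\qquad\tau_4=s_4-e_2.
\]
By Lemma~\ref{lem:translates}, it is enough to choose the $s_i$ so that
$|\bigcup_i(U+\tau_i)|\ge3|U|$ for every $U\subset S$.

Take a $\Q$-linear functional $\varphi$ with $\varphi(e_1)=1$ and
$\varphi(e_2)=0$. Let $s_1$ minimize and $s_2$ maximize $\varphi$ on $S$.
Then $\varphi\le\varphi(s_1+s_2)$ on $S+\tau_1$, while
$\varphi\ge\varphi(s_1+s_2)+1$ on $S+\tau_2$. These two sets are
therefore disjoint.

Since $\varphi(\tau_2-\tau_1)\ge1$, the vectors $\tau_2-\tau_1$ and $e_2$
are independent. Choose a functional $\psi$ with $\psi(e_2)=1$ and
$\psi(\tau_1)=\psi(\tau_2)$, and call this common value $a$. Let $s_3$
maximize and $s_4$ minimize $\psi$ on $S$. On $S+\tau_1$ and $S+\tau_2$,
the values of $\psi$ lie in $[a+\psi(s_4),a+\psi(s_3)]$. They lie
strictly above this interval on $\{u\in U:\psi(u)\ge a\}+\tau_3$, and
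strictly below it on $\{u\in U:\psi(u)<a\}+\tau_4$. These last two sets
supply $|U|$ further points.
\end{proof}

\begin{proposition}[Distances in stretched grids]\label{prop:distances}
Let $a_1,\dots,a_n>0$ be algebraically independent over $\Q$, let
$A\subset\R$ be finite, and put $P=a_1A\times\dots\times a_nA$. Then some
point of $P$ determines at least $|P|^{1/2-C_1/(2\sqrt n)}$ distinct
distances to the points of $P$.
\end{proposition}

\begin{proof}
For $x,y\in A^n$, put $\Delta_y(x)=\sum_ia_i^2(x_i-y_i)^2$. As a function
of $x$, the difference $\Delta_z(x)-\Delta_y(x)$ is a constant plus
$\sum_ic_ix_i$, where $c_i=2a_i^2(y_i-z_i)$. Choose a valuation that is
trivial on $\Q$ and has $\nu(a_i^2)=e_i$. In
Proposition~\ref{prop:transfer}, take $\Lambda=\Z^n$ and
$y_i-z_i=b(t_i)$, with the $t_i$ independent and uniform in $B$. By
\eqref{eq:simplex} with $\ell=1$, there are $y,z\in A^n$ for which
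\[
 |\Delta_y(A^n)|\,|\Delta_z(A^n)|\ge|c_1A+\dots+c_nA|
 \ge|A|^{n-C_1\sqrt n}.
\]
One of the two factors on the left has the asserted size.
\end{proof}

The upper bound comes from sets of polynomials with bounded degree and
height, as in the linear example of Konyagin and \L aba \cite{KL}.

\begin{proposition}[Coefficient boxes]\label{prop:boxes}
Let $K$ be an infinite field with $\kappa=\kappa(K)<\infty$, and let $f$
be a polynomial over $K$ of degree at most $d$, where $d\ge1$. Then
$\alpha_K(f)\le d^\kappa$.
\end{proposition}

\begin{proof}
If $\kappa=0$, then $K$ contains arbitrarily large finite subfields $A$
containing the coefficients of $f$. For these, $f(A)\subset A$. We may
therefore assume $\kappa\ge1$.

Let $\xi_1,\dots,\xi_\tau$ be a transcendence basis of $K$ over its prime
field. Let $R$ be $\Z[\xi_1,\dots,\xi_\tau]$ or
$\F_p[\xi_1,\dots,\xi_\tau]$, according to the characteristic. The
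coefficients of $f$ generate a finite extension of the fraction field of
$R$; fix a basis $\omega_1,\dots,\omega_\rho$ of this extension. Choose a
nonzero $q\in R$ such that
\[
 q\,c\,\omega_{i_1}\cdots\omega_{i_j}\in R\omega_1+\dots+R\omega_\rho
\]
for every coefficient $c$ of $f$, every $0\le j\le d$, and all indices
$i_1,\dots,i_j$. Below, $M$ denotes a large integer depending only on
these fixed data.

Suppose that the characteristic is zero, so $\kappa=\tau+1$. Let
$R(N,T)$ consist of the elements of $R$ with degree less than $N$ in each
variable and coefficients in $[-T,T]$. Put
$A=\sum_i\omega_iR(N,2^N)$. A product of at most $d$ elements of
$R(N,2^N)$ lies in $R(dN,(N^\tau2^N)^d)$. Hence
\[
 q\,f(A)\subset\sum_i\omega_iR\bigl(dN+M,\ M(N^\tau2^N)^d\bigr).
\]
As $N\to\infty$, counting coefficients gives
\[
 \log|A|=(1+o(1))\rho N^{\tau+1}\log2,\qquad
 \log|f(A)|\le(1+o(1))\rho(dN)^{\tau+1}\log2.
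\]

In characteristic $p$ we have $\kappa=\tau$. Use the same construction,
with all coefficients in $\F_p$ allowed. Then
$\log|A|=\rho N^\tau\log p$ and $\log|f(A)|\le\rho(dN+M)^\tau\log p$. In
both cases $\alpha_K(f)\le d^\kappa$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:sharp}]
Part (i) is Proposition~\ref{prop:boxes}, and part (ii) was proved in
Section~\ref{sec:sharp}. Together they give \eqref{eq:sharp} whenever
$\kappa(K)\ge1$, including the case $\kappa(K)=\infty$. If
$\kappa(K)=0$, the polynomial $x^d$ takes at least $|A|/d$ values on $A$,
so the supremum equals $1$.
\end{proof}

\begin{remark}[Scope]
Proposition~\ref{prop:boxes}, applied to a finitely generated subfield,
shows that linear polynomials have exponent at most one. Thus $d\ge2$ is
necessary in Theorem~\ref{thm:linear}(i). We do not decide whether the
supremum in \eqref{eq:sharp} is attained when $2\le\kappa(K)<\infty$, and
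we do not claim that the constant $1/4$ for generic quadratic forms is
optimal. All the lower bounds concern a single finite set used in every
variable. They depend on exact valuations and do not give estimates for
covering numbers or Hausdorff dimension.
\end{remark}

\end{document}
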